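\documentclass[reqno]{amsart}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\sgn}{sgn}

\subjclass[2020]{Primary: 11D45; Secondary: 11D61, 11G50, 11R18}
\keywords{Roots of unity, vanishing sum, unit equation.}

\begin{document}

\title[Linear equations in roots of unity]{Linear equations have at most $n^{n+o(n)}$ nondegenerate solutions in roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solution of $a_1\zeta_1+\cdots+a_n\zeta_n=1$ in roots of unity is \textit{nondegenerate} if no subsum on the left vanishes.
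Permuting the unknowns can produce $n!$ such solutions, while Evertse showed that there are never more than $(n+1)^{3(n+1)^2}$, whatever the nonzero complex coefficients.
We prove that the largest possible number is $\exp(n\log n+O(n\log\log n))$.
We deduce that there are at most $\exp(O(k\log\log k))$ minimal vanishing sums of $k$ roots of unity, up to rotation.
We also lower the bound on the number of nondegenerate solutions in a multiplicative group of rank $r$ from $(8n)^{4n^4(n+r+1)}$ to $\exp(O(n^2+nr\log n))$.
\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

Linear relations among roots of unity describe equilateral polygons with rational angles, torsion points on hypersurfaces, and the simplest case of the unit equation.
We consider
\begin{equation}\label{eqnMain}
a_1\zeta_1+\cdots+a_n\zeta_n=1,
\end{equation}
where the $a_i$ are nonzero complex numbers and the unknowns $\zeta_i$ are roots of unity.
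A solution is \textit{nondegenerate} if $\sum_{i\in I}a_i\zeta_i\neq0$ for every nonempty set $I$ of indices.
Some such restriction is needed, since a vanishing subsum can be rotated freely.
Let $\nu(n)$ denote the supremum of the number of nondegenerate solutions over all choices of the coefficients.

For example, choose $n$ distinct roots of unity with positive real part, and let each $a_i$ be the reciprocal of their sum.
Every ordering of these roots is a nondegenerate solution, so $\nu(n)\geq n!$.

The known upper bounds are much larger.
For rational coefficients, a theorem of Mann \cite{Mann} implies that there are at most $\exp(O(n^2))$ nondegenerate solutions, and its refinement by Conway and Jones \cite{CJ} gives $\exp(O(n^{3/2}\sqrt{\log n}))$.
Dvornicich and Zannier \cite{DZ} extended these results to coefficients in a number field, with a dependence on the field.
Schlickewei \cite{Schlickewei} obtained the first bound for arbitrary coefficients, $\nu(n)\leq2^{4(n+1)!}$, and in 1999 Evertse \cite{Evertse} improved this to
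\[
\nu(n)\leq(n+1)^{3(n+1)^2}.
\]
To our knowledge the order of growth of $\log\nu(n)$, between $n\log n$ and $n^2\log n$, has remained open since then, as has the corresponding question for rational coefficients.

Hare and Mossinghoff \cite{HM} counted one family of such relations, those describing Reinhardt polygons.
By a theorem of de Bruijn \cite{deBruijn}, every integer relation among roots of unity is a superposition of rotated regular polygons with a prime number of vertices.
Hare and Mossinghoff treated a relation as a sum of pieces with different periods, which they chose independently block by block, arranging for the overlaps to cancel.
De Bruijn's polygons appear in both of our bounds.
Projecting away the periodic pieces shows that few roots of unity can correlate strongly with a given vector, and together with a sampling argument this gives an upper bound.
Superposing the pieces gives a lower bound.
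Throughout, $C$ denotes an absolute constant, all implied constants are absolute, and $\beta=(1+\sqrt5)/2$.

\begin{thm}\label{thmUpper}
For every $n\geq1$ we have $\nu(n)\leq n!\,(C\log^4 2n)^n$.
In particular,
\[
\log\nu(n)=n\log n+O(n\log\log n)\qquad(n\to\infty).
\]
\end{thm}

The same asymptotic formula holds if the coefficients are required to be rational, and permutations alone do not account for the maximum.

\begin{thm}\label{thmLower}
The equation $\zeta_1+\cdots+\zeta_n=-1$ has at least $n!\,(\beta-o(1))^n$ nondegenerate solutions.
\end{thm}

A \textit{minimal vanishing sum} of weight $k$ is a multiset of $k$ roots of unity with sum zero, no proper nonempty part of which has sum zero.
Let $M(k)$ be the number of these up to rotation.
Poonen and Rubinstein \cite{PR} listed them for $k\leq12$.
The best general estimate we know of is $M(k)\leq\exp(O(k^{3/2}\sqrt{\log k}))$, which follows from \cite{CJ}.

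\begin{thm}\label{thmMinimal}
We have $(\beta-o(1))^k\leq M(k)\leq(C\log^4 2k)^k$.
\end{thm}

Finally, the unknowns in \eqref{eqnMain} may be allowed to range over a subgroup of $(\C^*)^n$ of finite rank $r$.
Let $A(n,r)$ be the supremum of the number of nondegenerate solutions over all coefficients and all subgroups of rank at most $r$.
Evertse, Schlickewei, and Schmidt \cite{ESS} proved that $A(n,r)\leq\exp((6n)^{3n}(r+1))$, and Amoroso and Viada \cite{AV} reduced this to $(8n)^{4n^4(n+r+1)}$.
A cruder form of our argument applies to points of small height and gives the following.

\begin{thm}\label{thmRank}
For $n\geq2$ and $r\geq0$ we have $A(n,r)\leq\exp\bigl(C(n^2+nr\log n)\bigr)$.
\end{thm}

We do not claim that Theorem~\ref{thmRank} is sharp, and we do not decide whether the logarithmic factors in Theorems~\ref{thmUpper} and~\ref{thmMinimal} can be removed.

Section~\ref{secPatterns} constructs families of prescribed ratios among the unknowns, and verifies that every solution matches a member of one of them.
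Section~\ref{secCounting} bounds the sizes of these families and proves Theorem~\ref{thmUpper}.
Section~\ref{secEqual} treats equal coefficients and proves Theorems~\ref{thmLower} and~\ref{thmMinimal}.
Section~\ref{secRank} proves Theorem~\ref{thmRank}.

\section{Constructing patterns}\label{secPatterns}

We work with the homogeneous equation in $k=n+1\geq2$ unknowns,
\begin{equation}\label{eqnHom}
a_1x_1+\cdots+a_kx_k=0.
\end{equation}
Here a solution is nondegenerate if no proper nonempty subsum vanishes, and proportional solutions are identified when we count.
Normalizing $x_k=1$ recovers \eqref{eqnMain}.
In this section we fix the coefficients and a positive integer $N$, and consider solutions with coordinates in the group $\U_N$ of $N$th roots of unity.
No estimate will depend on $N$.

\subsection{Periodic pieces and short lists}
Let $T=(\mathbb{Z}/N\mathbb{Z})^*$, and let $\mathcal{H}$ be the space of complex functions on $T$ with inner product
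\[
\ip{g}{g'}=\frac1{\varphi(N)}\sum_{t\in T}g(t)\overline{g'(t)}.
\]
For $\zeta\in\U_N$ put $\chi_\zeta(t)=\zeta^t$.
The linear relations among the $\chi_\zeta$ are spanned by de Bruijn's regular polygons.
Our first lemma shows that these relations cost only a logarithm in Bessel's inequality.
It is a form of the large sieve; compare \cite{Montgomery}.

\begin{lem}\label{lemBessel}
If $y$ is a positive integer, $Z\subseteq\U_N$ has at most $y$ elements, and $g\in\mathcal{H}$, then
\[
\sum_{\zeta\in Z}\abs{\ip{g}{\chi_\zeta}}^2\ll\norm{g}^2\log2y.
\]
\end{lem}

\begin{proof}
It suffices to bound the operator norm of the Gram matrix of the $\chi_\zeta$ with $\zeta\in Z$.
By the formula for Ramanujan sums, its $(\zeta,\xi)$ entry is $\mu(d)/\varphi(d)$, where $d$ is the order of $\zeta/\xi$.

Let $Q$ be the product of the primes $p\leq y$ dividing $N$.
For $p\mid Q$, let $E_p$ be the operator that averages a function on $\U_N$ over each coset of $\U_p$, that is, over each regular $p$-gon.
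The $E_p$ are commuting orthogonal projections.
Hence $P=\prod_{p\mid Q}(1-E_p)$, which removes all of these periodic pieces, is an orthogonal projection as well.
Its $(\zeta,\xi)$ entry is $0$ if $d\nmid Q$, and otherwise it is
\[
\prod_{p\mid d}\Bigl(-\frac1p\Bigr)\prod_{p\mid Q/d}\Bigl(1-\frac1p\Bigr)=\frac{\varphi(Q)}{Q}\cdot\frac{\mu(d)}{\varphi(d)}.
\]
If $d\nmid Q$, then either $\mu(d)=0$ or $d$ has a prime factor exceeding $y$, so $\abs{\mu(d)/\varphi(d)}\leq1/y$.
The Gram matrix is therefore $Q/\varphi(Q)$ times a principal submatrix of $P$, plus a matrix with entries of modulus at most $1/y$.
Its norm is at most $Q/\varphi(Q)+1$, which is $O(\log2y)$ by Mertens' theorem.
\end{proof}

For each $t\in T$, extend the automorphism $\zeta\mapsto\zeta^t$ of $\Q(\U_N)$ to an embedding $\sigma_t$ of the finitely generated field $\Q(\U_N,a_1,\ldots,a_k)$ into $\C$.
Define
\[
u_i(t)=\frac{\sigma_t(a_i)}{\bigl(\sum_{j=1}^k\abs{\sigma_t(a_j)}^2\bigr)^{1/2}},\qquad w_i=\norm{u_i}^2.
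\]
Then $\sum_i\abs{u_i(t)}^2=1$ for every $t$, and so $\sum_iw_i=1$.
For $g\in\mathcal{H}$ and $\theta>0$, define the \textit{list}
\[
\mathcal{L}(g,\theta)=\{(i,\zeta):1\leq i\leq k,\ \zeta\in\U_N,\ \abs{\ip{g}{u_i\chi_\zeta}}\geq\theta\}.
\]

\begin{lem}\label{lemList}
If $B\geq1$ and $\norm{g}^2\leq B\theta^2$, then $\abs{\mathcal{L}(g,\theta)}\ll B\log2B$.
\end{lem}

\begin{proof}
Let $y\geq1$ be the size of the list.
Since $\ip{g}{u_i\chi_\zeta}=\ip{g\overline{u_i}}{\chi_\zeta}$, applying Lemma~\ref{lemBessel} to each $g\overline{u_i}$ yields
\[
y\theta^2\ll\sum_i\norm{g\overline{u_i}}^2\log2y=\norm{g}^2\log2y.
\]
Thus $y\ll B\log2y$.
This gives first $y\ll B^2$, and then $y\ll B\log2B$.
\end{proof}

Given a solution $x\in\U_N^k$, we write $v_i=u_i\chi_{x_i}$.
Applying each $\sigma_t$ to \eqref{eqnHom} shows that
\begin{equation}\label{eqnZero}
\sum_{i=1}^kv_i=0,\qquad\text{and hence}\qquad\sum_{i\neq j}\ip{v_i}{v_j}=-w_j\quad\text{for each }j.
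\end{equation}
Multiplication by $\chi_\zeta$ is unitary, so
\begin{equation}\label{eqnRatio}
\ip{v_j}{v_i}=\ip{u_j}{u_i\chi_{x_i/x_j}}.
\end{equation}

\subsection{Description}\label{subsecDescription}
A \textit{pattern of size $f$}, where $1\leq f\leq k-1$, consists of an index $i_0$, its \textit{center}, and a set of $f$ pairs $(i,\zeta)$ whose indices are distinct and different from $i_0$.
A solution $x$ \textit{matches} the pattern if $x_i=\zeta x_{i_0}$ for each of these pairs.

Put $\ell=8\log2k$, so that $\ell\geq8$ and $\ell\geq1+\frac12+\cdots+\frac1k$.
Arranging numbers in decreasing order gives the following principle.
\begin{itemize}
\item[($*$)] If at most $k$ nonnegative numbers have sum $S>0$, then for some $f\geq1$ at least $f$ of them are at least $S/(f\ell)$.
\end{itemize}
Applying this to the $w_i$, we fix a set $J$ of $m\geq1$ indices with
\[
w_j\geq\omega:=\frac1{m\ell}\qquad(j\in J).
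\]
We also set
\[
\pi_i=\frac12\Bigl(w_i+\frac1k\Bigr),\qquad s=\Bigl\lfloor\frac m\ell\Bigr\rfloor,\qquad\eta=\frac{\omega}{8k^2}.
\]
The $\pi_i$ sum to $1$, and they satisfy $1/\pi_i\leq2k$ and $w_i/\pi_i\leq2$.
None of these quantities depends on a solution.

We define two kinds of families of patterns.
For $j\in J$, let $\mathcal{A}_j(f)$ consist of the patterns of size $f$ with center $j$ whose pairs all lie in
\begin{equation}\label{eqnListA}
\mathcal{L}(u_j,\theta),\qquad\text{where}\quad\theta^2=\frac{w_j}{1024fk\ell^3}.
\end{equation}

For the second kind, let $D$ consist of $1$ and every $\zeta$ that occurs in one of the lists $\mathcal{L}(u_i,\eta)$ with $1\leq i\leq k$.
A \textit{seed} of length $c\geq1$ is a sequence $(i_1,\xi_1),\ldots,(i_c,\xi_c)$ of indices and elements of $\U_N$, with $\xi_1=1$, in which each later $\xi_b$ is the product of an earlier one and two elements of $D$.
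Indices may repeat.
When $s\geq1$, the \textit{vector} of this seed is
\[
g=\frac1s\sum_{b=1}^c\frac{u_{i_b}\chi_{\xi_b}}{\pi_{i_b}}.
\]
Let $\mathcal{B}(f)$ consist of the patterns of size $f$ for which there is a seed with
\begin{equation}\label{eqnSeed}
c\leq\frac{8f}{\ell}\qquad\text{and}\qquad\norm{g}^2\leq144fk\ell^3\omega^2,
\end{equation}
such that the center of the pattern is $i_1$ and all its pairs lie in $\mathcal{L}(g,\omega/4)$.
If $s=0$, let $\mathcal{B}(f)$ be empty.

The kind of pattern that a solution $x$ matches depends on the quantities
\[
W_j=\sum_{i\neq j}\frac{\abs{\ip{v_i}{v_j}}^2}{\pi_i}.
\]
We call $j\in J$ \textit{tight} for $x$ if $W_j>mw_j^2/(512\ell)$, and \textit{loose} otherwise.

\subsection{Example}
Suppose that every $a_i$ is $1$.
Then $w_i=\pi_i=1/k$, and we may take $m=k$.
If $k$ is even and $x$ consists of antipodal pairs, then $W_j\geq kw_j^2$.
Every index is tight, and a pattern of size $1$ records its partner.

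Suppose instead that $k=N=p$ is a large prime and $x$ is an ordering of $\U_p$.
Now $\ip{v_i}{v_j}=-1/(p(p-1))$ for $i\neq j$, and every index is loose.
To locate the other terms from a single one we would need $B\asymp p^3$ in Lemma~\ref{lemList}, which is too large.
However, a seed made of $s$ distinct terms of $x$ has a vector $g$ with $\norm{g}^2\leq p/s$, and the inner product of $g$ with each remaining term, suitably rotated, is $-1/(p-1)$.
This allows $B\asymp p^2\log p$.
Selecting $f\asymp p$ entries from the resulting list, in no particular order, costs only $p^{1+o(1)}$ choices per entry.

\subsection{Verifying the construction}

\begin{lem}\label{lemTight}
If $j\in J$ is tight for $x$, then $x$ matches a pattern in $\mathcal{A}_j(f)$ for some $f$.
\end{lem}

\begin{proof}
Since $1/\pi_i\leq2k$ and $mw_j\geq1/\ell$, we have
\[
\sum_{i\neq j}\abs{\ip{v_i}{v_j}}^2\geq\frac{W_j}{2k}>\frac{w_j}{1024k\ell^2}.
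\]
By ($*$), for some $f$ there are $f$ indices $i\neq j$ with $\abs{\ip{v_i}{v_j}}^2\geq w_j/(1024fk\ell^3)$.
By \eqref{eqnRatio}, the corresponding pairs $(i,x_i/x_j)$ lie in the list \eqref{eqnListA}.
\end{proof}

\begin{lem}\label{lemLoose}
If at least $m/2$ indices are loose for $x$, then $x$ matches a pattern in $\mathcal{B}(f)$ for some $f$.
\end{lem}

\begin{proof}
By \eqref{eqnZero} and the Cauchy--Schwarz inequality, $w_j^2\leq W_j$ for every $j$.
Since some index is loose, it follows that $m/\ell\geq512$, and so
\[
\frac m{2\ell}\leq s\leq\frac m\ell\leq\frac m8.
\]
Call indices $i$ and $i'$ \textit{adjacent} if $i=i'$ or $\abs{\ip{v_i}{v_{i'}}}\geq\eta$.
In this case $x_{i'}/x_i\in D$, by \eqref{eqnRatio}.

First, we select a sample.
Choose $i_1,\ldots,i_s$ independently at random with the distribution $\pi$, and put
\[
G=\frac1s\sum_{b=1}^s\frac{v_{i_b}}{\pi_{i_b}}.
\]
Each summand has mean zero by \eqref{eqnZero}, so $\E\norm{G}^2=s^{-1}\sum_iw_i/\pi_i\leq2k/s$.
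Thus $\norm{G}^2\leq8k/s$ with probability at least $3/4$.

For a loose index $j$, let
\[
Y_j=\frac1s\sum_b\frac{\ip{v_{i_b}}{v_j}}{\pi_{i_b}},
\]
where the sum runs over those $b$ for which $i_b$ is adjacent to $j$ and $i_b\neq j$.
By \eqref{eqnZero}, the mean of $Y_j$ is within $k\eta\leq w_j/4$ of $-w_j$.
Its variance is at most $W_j/s\leq w_j^2/256$.
By Chebyshev's inequality, $\abs{Y_j}<w_j/2$ with probability at most $1/16$.
Hence, with probability at least $1/2$, this happens for at most $m/8$ loose indices.

Fix a sample for which both events occur.
Discard these at most $m/8$ indices, as well as the at most $s\leq m/8$ indices in the sample.
There remains a set $U$ of at least $m/4$ loose indices, none of them sampled, with $\abs{Y_j}\geq\omega/2$ for each $j\in U$.

Second, we split the sample into connected parts.
Form a graph on $\{1,\ldots,s\}$ by joining $b$ and $b'$ when some index is adjacent to both $i_b$ and $i_{b'}$.
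For each component $V$, put $G_V=s^{-1}\sum_{b\in V}v_{i_b}/\pi_{i_b}$.
If $b$ and $b'$ lie in different components, then $i_b$ and $i_{b'}$ are not adjacent.
Therefore
\begin{equation}\label{eqnNorms}
\sum_V\norm{G_V}^2\leq\norm{G}^2+4k^2\eta\leq\frac{9k}{s}\leq\frac{18k\ell}{m}.
\end{equation}
Let $j\in U$.
Since $Y_j\neq0$, there is some $b$ with $i_b$ adjacent to $j$, and all such $b$ lie in one component $V$.
Assign $j$ to that component, and let $U_V$ be the set of indices assigned to $V$.
For $j\in U_V$, the terms of $\ip{G_V}{v_j}$ that are not in $Y_j$ contribute at most $2k\eta\leq\omega/4$, so
\begin{equation}\label{eqnDetect}
\abs{\ip{G_V}{v_j}}\geq\omega/4.
\end{equation}

Third, we choose one component.
From $s\leq m/\ell$ and \eqref{eqnNorms} we obtain
\[
\sum_V\Bigl(\frac{\ell\abs{V}}{8}+\frac{m^2\norm{G_V}^2}{144k\ell}\Bigr)\leq\frac m8+\frac m8\leq\sum_V\abs{U_V}.
\]
Hence for some $V$ the number $f=\abs{U_V}$ is at least the corresponding term on the left.
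In particular $f\geq1$, $\abs{V}\leq8f/\ell$, and $\norm{G_V}^2\leq144fk\ell^3\omega^2$.

Order $V$ so that each element after the first is joined to an earlier one.
Let $i_0$ be the sampled index belonging to the first element.
In this order, the pairs $(i_b,x_{i_b}/x_{i_0})$ with $b\in V$ form a seed.
Its vector is $g=G_V\overline{\chi_{x_{i_0}}}$, so \eqref{eqnSeed} holds.
By \eqref{eqnDetect}, the $f$ pairs $(j,x_j/x_{i_0})$ with $j\in U_V$ lie in $\mathcal{L}(g,\omega/4)$.
Since $i_0\notin U$, they form a pattern with center $i_0$.
This pattern belongs to $\mathcal{B}(f)$, and $x$ matches it.
\end{proof}

\subsection{Remarks}
Two familiar devices appear in the last proof.
Approximating a sum of vectors by a weighted random sample is Maurey's empirical method \cite{Pisier}.
Describing an object by a small part that confines much of the rest to a short list goes back to Kleitman and Winston \cite{KW}.
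An additional difficulty here is that an arbitrary element of $\U_N$ has no short description.
This is why a seed is required to be connected through $D$.

\section{Counting solutions}\label{secCounting}

We first bound the number of patterns in each family.

\begin{thm}\label{thmFamilies}
There is an absolute constant $C_0$ such that each of the families $\mathcal{A}_j(f)$ and $\mathcal{B}(f)$ has at most $K^f$ members, where $K=K(k)=C_0k\log^4 2k$.
\end{thm}

\begin{proof}
Lemma~\ref{lemList} applies to the list \eqref{eqnListA} with $B=1024fk\ell^3$.
It applies to $\mathcal{L}(g,\omega/4)$ with $B=2304fk\ell^3$ whenever \eqref{eqnSeed} holds.
Since $f<k$, each of these lists has at most $C_1fk\ell^4$ entries, for an absolute constant $C_1$.
A set with $y$ elements has at most $(ey/f)^f$ subsets of size $f$, so each list gives rise to at most $(eC_1k\ell^4)^f$ patterns with a given center.
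This proves the bound for $\mathcal{A}_j(f)$.

For $\mathcal{B}(f)$ it remains to count seeds.
We have $\norm{u_i}\leq1$ and $1/\eta\leq8k^3\ell$, so Lemma~\ref{lemList} gives $\abs{D}\leq(2k)^{O(1)}$.
In a seed of length $c\leq k$, each entry can be chosen in at most $k\cdot k\abs{D}^2$ ways.
By \eqref{eqnSeed} we need only consider $c\leq f/\log2k$, so there are at most $e^{O(f)}$ relevant seeds.
Each determines its list and the center of the pattern, and the bound follows.
\end{proof}

Next, matching a pattern shortens the equation.
We put $\nu(0)=1$.

\begin{lem}\label{lemMerge}
At most $\nu(k-1-f)$ nondegenerate solutions of \eqref{eqnHom} match a given pattern of size $f$.
\end{lem}

\begin{proof}
If $f=k-1$, then the pattern determines the solution up to a common factor.
Otherwise, merge the center $i_0$ and the $f$ other indices of the pattern into the single term $(a_{i_0}+\sum a_i\zeta)x_{i_0}$, the sum running over the pairs of the pattern.
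If some nondegenerate solution matches, then the new coefficient is nonzero.
Deleting the $f$ merged coordinates maps the matching nondegenerate solutions injectively to nondegenerate solutions of the new equation, which has $k-f$ terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmUpper}]
We show by induction that $\nu(k-1)\leq(4K(k))^{k-1}$, the case $k=1$ being trivial.
Let $k\geq2$, and let $X$ be a finite set of nondegenerate solutions of \eqref{eqnHom} in roots of unity, each with $x_k=1$.
Choose $N$ so that $X\subseteq\U_N^k$, and carry out the construction of Section~\ref{secPatterns}.
Since $K(k)$ increases with $k$, the inductive hypothesis gives
\[
\Sigma:=\sum_{f=1}^{k-1}K^f\nu(k-1-f)\leq(4K)^{k-1}\sum_{f\geq1}4^{-f}=\frac{(4K)^{k-1}}{3}.
\]

Fix $j\in J$.
By Lemma~\ref{lemTight}, Theorem~\ref{thmFamilies}, and Lemma~\ref{lemMerge}, the index $j$ is tight for at most $\Sigma$ members of $X$.
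Summing over the $m$ choices of $j$, we see that at most $2\Sigma$ members of $X$ have $m/2$ or more tight indices.
Every other member has more than $m/2$ loose indices, and using Lemma~\ref{lemLoose} in place of Lemma~\ref{lemTight} we find that there are at most $\Sigma$ of these.
Thus $\abs{X}\leq3\Sigma\leq(4K)^{k-1}$, which completes the induction.

With $n=k-1$, the stated bound follows from $(n+1)^n\leq e^nn!$ and $\log(2n+2)\leq2\log2n$.
The asymptotic formula follows because $\nu(n)\geq n!$.
\end{proof}

\section{The case $a_1=\cdots=a_n$}\label{secEqual}

For the lower bounds we superpose pieces with two different periods, making an independent choice in each block, in the manner of \cite{HM}.
We start with a regular $p$-gon and subtract an equilateral triangle at selected vertices, so that the overlapping terms cancel.
The sums obtained in this way are well known: they have type $(R_p:jR_3)$ in the notation of \cite{PR}.

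\begin{proof}[Proof of Theorem~\ref{thmLower}]
Let $k=n+1$, and let $p\geq5$ be a prime with $p\leq k<2p$.
Put $\xi=e^{2\pi i/p}$ and $\rho=e^{\pi i/3}$, so that $\rho+\overline{\rho}=1$.
Choose a set $S\subseteq\{1,\ldots,p-1\}$ of size $k-p$.
For $0\leq j<p$, let the $j$th block be $\{\rho\xi^j,\overline{\rho}\xi^j\}$ if $j\in S$, and $\{\xi^j\}$ otherwise.
The union of the blocks consists of $k$ distinct roots of unity, contains $1$, and has sum zero.
Different sets $S$ give different unions.

We claim that this vanishing sum is minimal.
A subsum has the form $\sum_jc_j\xi^j$, with each $c_j\in\{0,1,\rho,\overline{\rho}\}$ and $c_0\in\{0,1\}$.
The $p$th cyclotomic polynomial is irreducible over $\Q(\rho)$, so the subsum vanishes only if all the $c_j$ are equal.
If their common value is $0$, then the subsum is empty, and if it is $1$, then the subsum contains every block in full.

Ordering the $n$ terms other than $1$ now yields $n!\binom{p-1}{k-p}$ nondegenerate solutions of $\zeta_1+\cdots+\zeta_n=-1$.
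By the Prime Number Theorem we may take $p\sim\frac{5+\sqrt5}{10}k$, and then Stirling's formula gives $\binom{p-1}{k-p}=(\beta+o(1))^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMinimal}]
Each sum just constructed contains $1$, and a sum of weight $k$ has at most $k$ rotations containing $1$.
Hence $M(k)\geq\binom{p-1}{k-p}/k$, which gives the lower bound.

For the upper bound, take a minimal vanishing sum of weight $k$ with $d\geq2$ distinct roots, and rotate it so that one of them is $1$.
List the distinct roots as $x_1,\ldots,x_d$ with $x_d=1$, and let $a_1,\ldots,a_d$ be their multiplicities.
Then $(a_1,\ldots,a_d)$ is a composition of $k$, and $x$ is a nondegenerate solution of the corresponding equation.
There are $(d-1)!$ possible listings, and each determines the sum.
By Theorem~\ref{thmUpper},
\[
M(k)\leq\sum_{d=2}^k\binom{k-1}{d-1}\frac{\nu(d-1)}{(d-1)!}\leq(1+C\log^4 2k)^{k-1}.\qedhere
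\]
\end{proof}

\section{The case of positive rank}\label{secRank}

As in \cite{ESS}, we divide the solutions into those of small and those of large height, and treat the large ones with the Subspace Theorem.
The new ingredient is Lemma~\ref{lemSmall}, in which equidistribution of conjugates takes the place of Lemma~\ref{lemBessel}.
The use of equidistribution to study small points on tori goes back to Bilu \cite{Bilu}.

Let $h$ denote the absolute logarithmic height.
For the places $v$ of a number field $F$, we normalize the absolute values $\norm{\cdot}_v$ so that $\sum_v\log\norm{z}_v=0$ and $\sum_v\abs{\log\norm{z}_v}=2h(z)$ for $z\in F^*$.
We write $\sgn z=z/\abs{z}$ for $z\in\C^*$.
Three published results are required.
\begin{itemize}
\item[(E)] (Mignotte \cite{Mignotte}; see also \cite{BM}.)
If $\gamma\neq0$ is algebraic of degree $d$, then the arguments of its conjugates have discrepancy $O\bigl((h(\gamma)+d^{-1}\log2d)^{1/3}\bigr)$.
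By Koksma's inequality, the average of $\sgn\gamma'$ over the conjugates $\gamma'$ of $\gamma$ satisfies the same bound.
\item[(D)] (A weak form of Dobrowolski's theorem \cite{Dobrowolski}.)
If $\gamma\neq0$ is algebraic of degree $d$ and is not a root of unity, then $h(\gamma)\gg d^{-2}$.
\item[(S)] (A special case of Evertse and Ferretti \cite[Theorem 2.1]{EF}.)
Let $n\geq2$ and $0<\delta\leq1$.
Put $L_0(y)=y_1+\cdots+y_n$, and $L_i(y)=y_i$ for $1\leq i\leq n$.
For each place $v$ of $F$, let $I_v$ be an $n$-element subset of $\{0,\ldots,n\}$, equal to $\{1,\ldots,n\}$ for almost all $v$.
Let $c_{iv}$, for $i\in I_v$, be real numbers, almost all zero, with $\sum_{i\in I_v}c_{iv}=0$ for each $v$ and $\sum_v\max_{i\in I_v}c_{iv}\leq1$.
Then the points $y\in F^n$ that satisfy
\[
\prod_v\max_{i\in I_v}\bigl(\norm{L_i(y)}_vQ^{-c_{iv}}\bigr)\leq Q^{-\delta}
\]
for some $Q\geq n^{1/\delta}$ lie in at most $4^n(n/\delta)^{O(1)}$ proper linear subspaces of $F^n$.
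\end{itemize}

\begin{lem}\label{lemSmall}
There is an absolute constant $c_1$ with the following property.
If $k\geq2$ and $a_1,\ldots,a_k$ are nonzero algebraic numbers, then \eqref{eqnHom} has at most $k^{c_1k}$ pairwise nonproportional nondegenerate solutions in nonzero algebraic numbers of height at most $k^{-c_1}$.
\end{lem}

\begin{proof}
For $k=2$ there is at most one solution.
Let $k\geq3$, put $\epsilon=k^{-c_1}$, and let $X$ be a finite nonempty set of such solutions.
Let $F$ be a number field containing the coefficients and all the coordinates.
Choose an embedding $\sigma\colon F\to\C$ and two solutions $x,x'\in X$ independently and uniformly at random.

Since $\E_\sigma\bigl\lvert\log\abs{\sigma x_i}\bigr\rvert\leq2\epsilon$, with probability at least $1-16k^2\epsilon$ we have $\bigl\lvert\log\abs{\sigma x_i}\bigr\rvert\leq1/(8k)$ for every $i$.
When this occurs, $\abs{\sigma x_i-\sgn\sigma x_i}\leq1/(4k)$ for every $i$.
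Let $j=j(\sigma)$ maximize $\abs{\sigma a_j}$, and set
\[
Z=1+\sum_{i\neq j}\sigma(a_i/a_j)\sgn\sigma(x_i/x_j).
\]
Then $\abs{Z}\leq k$ always, and by \eqref{eqnHom} we have $\abs{Z}\leq1/4$ on the event just described.
For large $c_1$ it follows that $\E\abs{Z}\leq1/2$.

Put $G_{ij}(\sigma)=\E_x\sgn\sigma(x_i/x_j)$.
Averaging $Z$ over $x$ and using $\abs{\sigma(a_i/a_{j(\sigma)})}\leq1$, we obtain
\[
\E_\sigma\sum_{i\neq j(\sigma)}\abs{G_{i,j(\sigma)}(\sigma)}\geq\frac12.
\]
Hence there is a fixed pair $i\neq j$ with $\E_\sigma\abs{G_{ij}}\geq1/(2k^2)$.
With $\tau=1/(8k^4)$ and $\gamma=x_ix_j'/(x_jx_i')$, this gives
\[
\E_{x,x'}\E_\sigma\sgn\sigma(\gamma)=\E_\sigma\abs{G_{ij}}^2\geq2\tau.
\]
Thus $\abs{\E_\sigma\sgn\sigma(\gamma)}\geq\tau$ for a proportion at least $\tau$ of the pairs $(x,x')$.

Consider such a pair.
We have $h(\gamma)\leq4\epsilon$, so if $c_1$ is large enough, then (E) shows that $\gamma$ has degree $O(\tau^{-4})$, and (D) shows that $\gamma$ is a root of unity.
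If its order is $d$, then $\E_\sigma\sgn\sigma(\gamma)=\mu(d)/\varphi(d)$, so $\varphi(d)\leq1/\tau$.
Since $\varphi(d)\geq\sqrt{d/2}$, there are at most $4\tau^{-4}$ possibilities for $\gamma$.
Fixing a suitable $x'$, we conclude that $x_i/x_j$ takes a single value on at least $\tau^5\abs{X}/4\geq k^{-37}\abs{X}$ members of $X$.

For these members, merge the $i$th and $j$th terms as in Lemma~\ref{lemMerge}.
The remaining coordinates are unchanged, so induction gives $\abs{X}\leq k^{37}(k-1)^{c_1(k-1)}$.
This is at most $k^{c_1k}$ if $c_1\geq37$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmRank}]
Let $X$ be a finite set of nondegenerate solutions of $a_1x_1+\cdots+a_nx_n=1$ that generates a group of rank at most $r$.
Consider the $\Q$-algebra generated by the coefficients, the coordinates of these solutions, their subsums, the nonzero differences of their coordinates, and the inverses of all these numbers.
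By the Nullstellensatz it has a homomorphism to a number field $F$.
The solutions remain distinct and nondegenerate under this map, and the rank does not increase.
We may therefore assume that everything lies in $F$.

For $x\in X$, put $y=(a_1x_1,\ldots,a_nx_n)$ and $\lambda(y)=(\log\norm{y_i}_v)_{i,v}$.
These vectors span a real space $E$ of dimension at most $r+1$, which we equip with the $\ell^1$ norm.
Each $e\in E$ has finite support and satisfies $\sum_ve_{iv}=0$ for every $i$.
By comparing volumes, any subset of a ball of radius $R$ in $E$ is covered by at most $(1+2R/\epsilon)^{r+1}$ balls of radius $\epsilon$ centered in that subset.
Put $\delta=1/(4n^2)$.

First, consider the solutions with $\norm{\lambda(y)}\leq\delta^{-1}\log n$.
Cover their vectors by $n^{O(r+1)}$ balls of radius $(n+1)^{-c_1}$, each centered at some $\lambda(y^*)$.
If $\lambda(y)$ lies in this ball, then the numbers $z_i=y_i/y_i^*$ have height at most $(n+1)^{-c_1}$, and $(z_1,\ldots,z_n,1)$ is a nondegenerate solution of $\sum_iy_i^*z_i-z_{n+1}=0$.
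By Lemma~\ref{lemSmall}, each ball accounts for at most $n^{O(n)}$ solutions.

Second, consider the remaining solutions, for which $Q=\exp\norm{\lambda(y)}$ exceeds $n^{1/\delta}$.
Cover the unit sphere of $E$ by $n^{O(r+1)}$ balls of radius $\delta$, and fix one of them, with center $e$ on the sphere.
Put $e_{0v}=0$ and $\kappa=\sum_v\max_{0\leq i\leq n}e_{iv}$.
The positive entries of $e$ sum to $1/2$, so $1/(2n)\leq\kappa\leq1/2$.
Form $I_v$ by omitting an index at which $e_{iv}$ is largest, omitting $0$ when possible.
Let $\bar e_v$ be the mean of the $e_{iv}$ with $i\in I_v$, and set $c_{iv}=e_{iv}-\bar e_v$.
Then
\[
\sum_v\bar e_v=-\frac\kappa n\leq-2\delta\qquad\text{and}\qquad\sum_v\max_{i\in I_v}c_{iv}\leq\kappa+\frac\kappa n\leq1.
\]
If $\lambda(y)/\norm{\lambda(y)}$ is within $\delta$ of $e$, then, since $L_0(y)=1$,
\[
\prod_v\max_{i\in I_v}\bigl(\norm{L_i(y)}_vQ^{-c_{iv}}\bigr)\leq Q^{\delta+\sum_v\bar e_v}\leq Q^{-\delta}.
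\]
By (S), all solutions of this second kind lie in at most $4^nn^{O(r+1)}$ proper linear subspaces.

The solutions in one such subspace satisfy a nontrivial relation $\sum_ib_ix_i=0$.
For each of them, the nonzero terms of this relation contain a minimal vanishing subsum.
Fix its index set $I$, in one of at most $2^n$ ways, and write $\abs{I}=d+1$, so that $1\leq d<n$.
The ratios of the $x_i$ with $i\in I$ form a nondegenerate solution of an equation in $d$ unknowns, so they can be chosen in at most $A(d,r)$ ways.
Once they are fixed, merging these terms in the original equation leaves a nondegenerate solution of an equation in $n-d$ unknowns.
In both steps the solutions lie in a homomorphic image of the original group, which has rank at most $r$.
We conclude that for some absolute constant $c$,
\[
A(n,r)\leq n^{c(r+1)}\Bigl(n^{cn}+8^n\max_{1\leq d<n}A(d,r)A(n-d,r)\Bigr)\qquad(n\geq2).
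\]

Put $S(n)=C_2^nn^{c(r+1)}$, where the absolute constant $C_2$ is so large that $8^n\leq C_2^n/2$ and $n^{cn}\leq C_2^{n(n-1)}/2$ for all $n\geq2$.
We have $A(1,r)=1$.
If $A(d,r)\leq S(d)^{d-1}$ for all $d<n$, then the maximum above is at most $S(n)^{n-2}$, and so $A(n,r)\leq S(n)^{n-1}$.
By induction this holds for every $n$, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} F. Amoroso and E. Viada, \textit{Small points on subvarieties of a torus}, Duke Math. J. \textbf{150} (2009), 407--442.

\bibitem{BM} R. Baker and D. Masser, \textit{Galois distribution on tori---a refinement, examples, and applications}, Int. Math. Res. Not. IMRN (2023).

\bibitem{Bilu} Yu. Bilu, \textit{Limit distribution of small points on algebraic tori}, Duke Math. J. \textbf{89} (1997), 465--476.

\bibitem{deBruijn} N. G. de Bruijn, \textit{On the factorization of cyclic groups}, Indag. Math. \textbf{15} (1953), 370--377.

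\bibitem{CJ} J. H. Conway and A. J. Jones, \textit{Trigonometric Diophantine equations (On vanishing sums of roots of unity)}, Acta Arith. \textbf{30} (1976), 229--240.

\bibitem{Dobrowolski} E. Dobrowolski, \textit{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{DZ} R. Dvornicich and U. Zannier, \textit{On sums of roots of unity}, Monatsh. Math. \textbf{129} (2000), 97--108.

\bibitem{Evertse} J.-H. Evertse, \textit{The number of solutions of linear equations in roots of unity}, Acta Arith. \textbf{89} (1999), 45--51.

\bibitem{EF} J.-H. Evertse and R. G. Ferretti, \textit{A further improvement of the Quantitative Subspace Theorem}, Ann. of Math. (2) \textbf{177} (2013), 513--590.

\bibitem{ESS} J.-H. Evertse, H. P. Schlickewei, and W. M. Schmidt, \textit{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. (2) \textbf{155} (2002), 807--836.

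\bibitem{HM} K. G. Hare and M. J. Mossinghoff, \textit{Most Reinhardt polygons are sporadic}, Geom. Dedicata \textbf{198} (2019), 1--18; arXiv:1405.5233.

\bibitem{KW} D. J. Kleitman and K. J. Winston, \textit{On the number of graphs without $4$-cycles}, Discrete Math. \textbf{41} (1982), 167--172.

\bibitem{Mann} H. B. Mann, \textit{On linear relations between roots of unity}, Mathematika \textbf{12} (1965), 107--117.

\bibitem{Mignotte} M. Mignotte, \textit{Sur un th\'eor\`eme de M. Langevin}, Acta Arith. \textbf{54} (1989), 81--86.

\bibitem{Montgomery} H. L. Montgomery, \textit{The analytic principle of the large sieve}, Bull. Amer. Math. Soc. \textbf{84} (1978), 547--567.

\bibitem{Pisier} G. Pisier, \textit{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. No. V, \'Ecole Polytechnique, Palaiseau, 1981.

\bibitem{PR} B. Poonen and M. Rubinstein, \textit{The number of intersection points made by the diagonals of a regular polygon}, SIAM J. Discrete Math. \textbf{11} (1998), 135--156.

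\bibitem{Schlickewei} H. P. Schlickewei, \textit{Equations in roots of unity}, Acta Arith. \textbf{76} (1996), 99--108.

\end{thebibliography}

\end{document}
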